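\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ree}{Re}

\title[Unique Continuation for Sobolev Metrics]{The Variable Coefficient Thin Obstacle Problem: Unique Continuation for Sobolev Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

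\begin{abstract}
We ask whether solutions of $\p_i a^{ij}\p_j w=0$, and of the associated thin obstacle problem, can vanish to infinite order if the metric is only $W^{1,p}$ regular with $p<\infty$. The answer depends on the dimension.

In three dimensions we prove strong unique continuation for all large finite $p$. In particular, every free boundary point has finite order. The proof rests on a Carleman estimate whose weight is built from the metric.

In dimension four and higher we construct a metric which lies in every $W^{1,p}$, $p<\infty$, and a nontrivial smooth solution which vanishes on a half-space. For such metrics the free boundary can have positive measure in the thin space. In these dimensions we also determine the exact Orlicz integrability of $\nabla a^{ij}$ which restores unique continuation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the order of vanishing in elliptic problems with Sobolev regular leading coefficients. Let $a=(a^{ij})$ be a symmetric, uniformly elliptic tensor field of class $W^{1,p}$, $p>n+1$, on a subset of $\R^{n+1}$. We consider the equation
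\begin{equation}\label{eq:int}
\p_i a^{ij}\p_j w=0
\end{equation}
and the \emph{thin obstacle} or \emph{Signorini problem}
\begin{equation}\label{eq:sig}
\begin{split}
\p_i a^{ij}\p_j w&=0 \text{ in } B_1^+,\\
w\geq 0,\quad \p_{n+1}w\leq 0,\quad w\,\p_{n+1}w&=0 \text{ on } B_1'.
\end{split}
\end{equation}
In \eqref{eq:sig} we always assume that $a^{i,n+1}=0$ on $B_1'$ for $i\leq n$. Locally, this can be arranged by Uraltseva's $W^{2,p}$ change of variables \cite[Proposition 2.1]{KRS}. The free boundary $\Gamma_w$ is the relative boundary of $\{w>0\}\cap B_1'$.

Koch, R\"uland and Shi \cite{KRS} introduced Carleman estimates into the study of \eqref{eq:sig}. Their blow-up analysis applies at points at which $w$ vanishes to finite order. They point out that their estimate does not rule out the remaining points, and they expect unique continuation to fail at this regularity. Already for \eqref{eq:int} this is the question of unique continuation for Sobolev metrics. We show that the expected failure occurs if $n+1\geq4$, and that for large $p$ it does not occur if $n+1=3$.

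\subsection{Main results}
We call $w$ \emph{doubling at $x_0$} if, for some $C$ and all small $r$,
\[
0<\|w\|_{L^2(B_{2r}(x_0))}\leq C\|w\|_{L^2(B_r(x_0))},
\]
with half-balls in the case of \eqref{eq:sig}. At such a point $w$ vanishes to at most finite order.

\begin{thm}[Unique continuation in three dimensions]\label{thm:3d}
Let $n+1=3$ and $a\in W^{1,p}$ with $p\geq 200$. Then:
\begin{itemize}
\item[(i)] A solution of \eqref{eq:int} in a connected open set either vanishes identically or is doubling at every point.
\item[(ii)] A solution of \eqref{eq:sig} is doubling at every point of $\Gamma_w$.
\end{itemize}
\end{thm}

In higher dimensions we use a finer scale of spaces. A \emph{gauge} is an increasing homeomorphism $P$ of $[0,\infty)$ with $P(s)\geq\sqrt s$. We write $a\in\mathcal W_P$ if $a\in W^{1,1}$ and $e^{P(|\nabla a|)}$ is integrable. Such a metric belongs to $W^{1,p}$ for every $p<\infty$.

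\begin{thm}[Failure in dimension four and higher]\label{thm:counter}
Let $n+1\geq4$, and let $P$ be a gauge with $\int_1^\infty P(s)s^{-2}ds<\infty$. Let $K\subset\R$ be closed and $\epsilon>0$. Then there are a symmetric tensor field $a\in\mathcal W_P$ on $B_1$, with $|a-I|\leq\epsilon$ in $B_1$ and $a=I$ on $B_1'$, and a solution $w\in C^\infty(B_1)$ of \eqref{eq:int} such that
\begin{itemize}
\item[(i)] $w$ and all its derivatives vanish on $\{x_1\in K\}$,
\item[(ii)] $w>0$ on $B_1'\cap\{x_1\notin K\}$, and $\p_{n+1}w=0$ on $B_1'$.
\end{itemize}
In particular, $w$ solves \eqref{eq:sig} and $\Gamma_w=B_1'\cap\{x_1\in\p K\}$.
\end{thm}

For $K=(-\infty,0]$ we obtain a nontrivial solution which vanishes on a half-space. For a Cantor set $K\subset(-1,1)$ of positive length we obtain a free boundary of positive $n$-dimensional measure, although the obstacle is zero. The condition on $P$ is sharp:

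\begin{thm}[The threshold]\label{thm:osgood}
Let $P$ be a gauge with $\int_1^\infty P(s)s^{-2}ds=\infty$, and let $a\in\mathcal W_P$. Then both conclusions of Theorem \ref{thm:3d} hold in every dimension.
\end{thm}

For instance, if $n+1\geq4$ and $P(s)\sim s(\log s)^{-\beta}$, then unique continuation holds in $\mathcal W_P$ if and only if $\beta\leq1$.

\begin{rmk}
Andreucci, Focardi and Spadaro \cite[Theorem 1.1]{AFS} proved that, for $W^{1,p}$ metrics with $p>n+1$, the free boundary points of finite order form an $(n-1)$-rectifiable set. In the situations of Theorems \ref{thm:3d} and \ref{thm:osgood}, their result therefore applies to the \emph{whole} free boundary. Theorem \ref{thm:counter} shows that for $n+1\geq4$ the restriction to finite order cannot be removed for any $p<\infty$.
\end{rmk}

\begin{rmk}
The exponent $200$ has not been optimized. Scaling suggests the condition $p>3$, which our method does not reach. The range $3<p<200$ in three dimensions remains open.
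\end{rmk}

\subsection{Context and literature}
In the plane, \eqref{eq:int} has the strong unique continuation property for all bounded measurable coefficients, see \cite{Al}. In higher dimensions the classical hypothesis is Lipschitz continuity \cite{AKS}, \cite{GL}, \cite{KT}. The examples of Pli\'s \cite{Pl}, Miller \cite{Mi} and Mandache \cite{Ma} show that H\"older continuity is not enough if $n+1\geq3$. Their coefficients oscillate along entire hyperplanes, with infinite variation in the normal direction, so they do not decide the Sobolev case. On the other hand, Wolff's theorem \cite{Wo} on gradient potentials gives weak unique continuation for \emph{scalar} coefficients in $W^{1,n+1}$. To our knowledge, neither a proof nor a counterexample was available for general $W^{1,p}$ metrics with $n+1<p<\infty$ in any dimension $n+1\geq3$.

Uniqueness is also known under Osgood type conditions on the modulus of continuity, see Tarama \cite{Ta} and Jeznach \cite{Je}. The hypothesis of Theorem \ref{thm:osgood} implies a condition of this kind, so we claim little novelty for its part (i). That theorem is included in order to cover the Signorini condition and to show that Theorem \ref{thm:counter} is optimal. The hypothesis of Theorem \ref{thm:3d} implies no Osgood condition.

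For the thin obstacle problem, the whole free boundary is rectifiable and has locally finite measure for constant \cite{FS} and for Lipschitz coefficients \cite{AFS}. For Sobolev metrics, the regular free boundary is studied in \cite{KRS2}, and the points of finite order in \cite{KRS} and \cite{AFS}. Large free boundaries were known to be produced by smooth, nonanalytic obstacles \cite{FR}.

\subsection{Difficulties and strategy}
A Carleman weight has to be subharmonic on every two-plane which contains its gradient \cite{Ho}. The metric enters this condition through an error of size $|\nabla a|$. For a Sobolev metric this error is unbounded, but it is large only on a set of small measure. Both main results come from asking what can happen on such a set.
\begin{itemize}
\item \emph{Three dimensions.} There is a convex function with small gradient whose Hessian is very large in \emph{one} direction at each point of the bad set. Adding it to the weight takes care of all planes except those which are almost orthogonal to this direction. In three dimensions essentially one plane is left. On it the error is a tangential divergence, and we remove it by solving a planar Poisson equation.
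\item \emph{Four dimensions.} Here three directions are left, which is enough room for the mechanism of Pli\'s. We run this mechanism only inside thin bands, which fill an arbitrarily small fraction of space. Between the bands the solution is almost a harmonic function of two variables.
\end{itemize}

Several ideas are borrowed. Adapting the weight to the coefficients by a volume count is in the spirit of \cite{Wo} and \cite{KT}. Lemma \ref{lem:convex} was suggested by the collapsing of small sets in \cite{ACP}, and its proof uses barycentric transport as in \cite{GJ}. The frequency in Section \ref{sec:freq} is that of \cite{GL}, with a weight as in \cite{Ku}. Alternating the direction of oscillation and absorbing small errors into the metric go back to \cite{Pl} and \cite{Mi}.

\subsection{Organization of the paper}
Section \ref{sec:pre} collects the results which we quote. In Section \ref{sec:carl} we prove the Carleman estimate and a three spheres inequality. Theorems \ref{thm:3d} and \ref{thm:osgood} are derived in Section \ref{sec:freq}. Section \ref{sec:counter}, which can be read independently, contains the proof of Theorem \ref{thm:counter}.

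\section{Preliminaries}\label{sec:pre}

\subsection{Auxiliary results and assumptions}
We treat \eqref{eq:int} and \eqref{eq:sig} together. In the case of \eqref{eq:sig}, integrals involving $w$ are taken over the upper half-space. We then extend the metric by $a(Rx)=Ra(x)R$, where $R$ is the reflection in $\{x_{n+1}=0\}$, and call it \emph{reflection symmetric}. Since $a^{i,n+1}=0$ on $B_1'$, the extension is again in $W^{1,p}$. A linear change of variables normalizes $a(x_0)=I$ at a given point. For $x_0\in B_1'$ it preserves the form of \eqref{eq:sig}.

Solutions of both problems are locally in $H^2\cap C^1$, up to $B_1'$, and satisfy
\begin{equation}\label{eq:local}
\sup_{B_\rho(x)}\big(|w|+\rho|\nabla w|\big)+\rho^{2-\frac{n+1}2}\|D^2w\|_{L^2(B_\rho(x))}\leq C\rho^{-\frac{n+1}2}\|w\|_{L^2(B_{2\rho}(x))}
\end{equation}
for $\rho\leq1$. Here $C$ depends on $n$, $p$, the ellipticity and $\|\nabla a\|_{L^p}$. For \eqref{eq:sig} this is due to Uraltseva \cite{U}, see also \cite[Proposition 1.1 and Lemma 3.1]{KRS}. As tangential derivatives vanish at the zeros of $w\geq0$, solutions of \eqref{eq:sig} satisfy
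\begin{equation}\label{eq:compl}
w\,\p_{n+1}w=0,\qquad \p_iw\,\p_{n+1}w=0\quad(i\leq n)\qquad\text{on }B_1'.
\end{equation}
Hence an integration by parts gives
\begin{equation}\label{eq:rellich}
\int (a\nabla w\cdot\nabla w)\dv X-2a^{ij}\p_iw\,\p_jX^k\p_kw+X^k\p_ka^{ij}\p_iw\,\p_jw=0
\end{equation}
for every compactly supported field $X\in W^{1,p}$, which in the case of \eqref{eq:sig} has to be tangential on $B_1'$.

We also use the Lipschitz truncation \cite{AF}. If $\nabla f\in L^p(\R^3)$ and $\lambda>0$, there is $f^0$ with $|\nabla f^0|\leq C\lambda$ which equals $f$ wherever the maximal function of $|\nabla f|$ is at most $\lambda$. By the maximal inequality,
\begin{equation}\label{eq:trunc}
\|\nabla(f-f^0)\|_{L^q}^q\leq C\lambda^{q-p}\|\nabla f\|_{L^p}^p\qquad\text{for }1\leq q\leq p.
\end{equation}

\subsection{Notation}
\begin{itemize}
\item $B_r^+=B_r\cap\{x_{n+1}\geq0\}$, $B_r'=B_r\cap\{x_{n+1}=0\}$ and $A_{r,s}=B_s\setminus\overline{B_r}$.
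\item $\p_Y=Y\cdot\nabla$. For a positive definite matrix $\alpha$, the term $\alpha$-orthonormal refers to the product $\alpha\xi\cdot\xi'$.
\item $\eta$ is a radial mollifier, supported in $B_1$ and positive on $\overline{B_{1/2}}$, and $\eta_\ell$ is its rescaling to $B_\ell$.
\item The constants $c,C>0$ may change from line to line. In Section \ref{sec:carl} they are absolute.
\end{itemize}

\section{A Carleman Estimate in Three Dimensions}\label{sec:carl}

\subsection{The Carleman estimate}
In this section $n+1=3$, $p=200$ and $\cA=A_{1/2,12}$. We fix a smooth radial function $\phi_0$ with $\phi_0(x)=|x|^{-1}$ for $|x|\geq\frac14$. We assume that $a$ is defined on $\R^3$ and that
\begin{equation}\label{eq:small}
|a-I|\leq\epsilon_0,\qquad \|\nabla a\|^p_{L^p(\R^3)}\leq J^{-181}.
\end{equation}
Here $\epsilon_0$ is a small absolute constant and the integer $J$ exceeds a large absolute constant. We set $\ell_*=2^{-J}$ and $a_*=a*\eta_{\ell_*}$. The inequalities of Morrey and H\"older give
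\begin{equation}\label{eq:moll}
|a-a_*|\leq C\ell_*^{1-\frac3p},\qquad |D^ia_*|\leq C\ell_*^{1-i-\frac3p}\ \ (i=1,2),\qquad [a_*]_{C^{1/2}}\leq C.
\end{equation}
Let $\cL=\p_ia^{ij}\p_j$ and $\cL_*=\p_ia_*^{ij}\p_j$.

\begin{prop}[Carleman estimate]\label{prop:carl}
Let $\tau$ exceed an absolute constant $\tau_0$, and assume \eqref{eq:small} with $J=\lceil\frac35\log_2\tau\rceil$. Then there is a smooth weight $\phi$, depending on $a$ and $\tau$, with $\|\phi-\phi_0\|_{C^1(\cA)}\leq\frac1{20}$, such that
\begin{equation}\label{eq:carl}
\tau^{\frac32}\|e^{\tau\phi}u\|_{L^2}\leq C\|e^{\tau\phi}\cL_*u\|_{L^2}
\end{equation}
for all $u\in H^2\cap C^1$ with compact support in $\cA$. If $a$ is reflection symmetric, then \eqref{eq:carl} also holds on the upper half-space for all such $u$ which satisfy \eqref{eq:compl}.
\end{prop}

The main point is the choice of $\phi$. For a matrix $\alpha$, a vector $\zeta$ and a symmetric tensor field $b$, define the quadratic form
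\[
G_{\alpha,\zeta}[b](\xi)=(\p_{\alpha\xi}b)\,\xi\cdot\zeta-\tfrac12(\p_{\alpha\zeta}b)\,\xi\cdot\xi .
\]
It differentiates $b$ only in the directions $\alpha\xi$ and $\alpha\zeta$. The Hessian of $\phi$ with respect to the metric is
\begin{equation}\label{eq:Q}
\cQ(\xi)=D^2\phi(a_*\xi,a_*\xi)+G_{a_*,\nabla\phi}[a_*](\xi).
\end{equation}
The following lemma is proved in Section \ref{sec:weight}.

\begin{lem}[The weight]\label{lem:weight}
Assume \eqref{eq:small}. Then there is $\phi\in C^\infty(\R^3)$ such that:
\begin{itemize}
\item[(a)] $\phi(0)=\phi_0(0)$ and $|\nabla(\phi-\phi_0)|\leq J^{-1}$.
\item[(b)] $|D^2\phi|\leq C\ell_*^{-11/20}$ and $|D^3\phi|\leq C\ell_*^{-7/5}$.
\item[(c)] If $x\in\cA$ and $\xi_1,\xi_2$ are $a_*(x)$-orthonormal with $\xi_1$ parallel to $\nabla\phi(x)$, then $\cQ(\xi_1)+\cQ(\xi_2)\geq c_0$. Here $c_0>0$ is absolute.
\item[(d)] If $a$ is reflection symmetric, then $\phi$ is even in $x_3$.
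\end{itemize}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:carl}]
Let $v=e^{\tau\phi}u$, $X=a_*\nabla\phi$ and $\beta=X\cdot\nabla\phi$. On $\cA$ we have $c\leq\beta\leq C$. The conjugated equation reads
\[
F:=e^{\tau\phi}\cL_*u=\cL_*v+\tau^2\beta v-2\tau\p_Xv-\tau(\dv X)v.
\]
Put $\xi_1=\beta^{-1/2}\nabla\phi$, $\mu=\cQ(\xi_1)-\frac{c_0}2$ and $\sigma=\mu+\frac12\dv X$. We have
\[
\cQ(\xi)=a_*^{ij}\xi_i\,\p_jX^k\xi_k-\tfrac12(\p_Xa_*)\xi\cdot\xi,\qquad \cQ(\nabla\phi)=\tfrac12\p_X\beta.
\]
Therefore an integration by parts yields
\begin{equation}\label{eq:comm}
-\int F(\p_Xv+\sigma v)=\int \cQ(\nabla v)+\mu\,a_*\nabla v\cdot\nabla v+\tfrac{c_0}2\tau^2\beta v^2+2\tau(\p_Xv)^2+\mathcal R,
\end{equation}
where
\[
\mathcal R=\tau(\dv X+2\sigma)v\,\p_Xv+v\,a_*\nabla\sigma\cdot\nabla v+\tau\sigma(\dv X)v^2.
\]
No boundary terms appear on the half-space. Indeed, $X$ is tangential by (d), and $\p_3v\,(\p_Xv+\sigma v)=0$ on $\{x_3=0\}$ by (d) and \eqref{eq:compl}.

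Since $\ell_*\sim\tau^{-3/5}$, (b) and \eqref{eq:moll} give
\[
|\cQ|+|\mu|+|\sigma|+|\dv X|\leq C\tau^{0.33},\qquad|\nabla\sigma|\leq C\tau^{0.84}.
\]
At each point write $\nabla v=s_1\xi_1+s_2\xi_2$ with $\xi_1,\xi_2$ as in (c), so that $s_1=\beta^{-1/2}\p_Xv$. By (c),
\[
\cQ(\nabla v)+\mu\,a_*\nabla v\cdot\nabla v\geq\tfrac{c_0}2s_2^2-C\tau^{0.33}\big(s_1^2+|s_1s_2|\big)\geq\tfrac{c_0}4s_2^2-C\tau^{0.66}s_1^2 .
\]
For large $\tau$, the last term and $\mathcal R$ are absorbed by the positive terms in \eqref{eq:comm}. Thus
\[
\tau^2\|v\|_{L^2}^2+\tau\|\p_Xv\|_{L^2}^2\leq C\|F\|_{L^2}\big(\|\p_Xv\|_{L^2}+\tau^{\frac12}\|v\|_{L^2}\big),
\]
which implies \eqref{eq:carl}.
\end{proof}

\subsection{A consequence of the Carleman estimate}

\begin{cor}[Three spheres inequality]\label{cor:three}
Let $a$ and $\tau$ be as in Proposition \ref{prop:carl}, with $\tau_0$ enlarged if necessary. Let $w$ solve \eqref{eq:int} in $B_{13}$, or let $a$ be reflection symmetric and let $w$ solve \eqref{eq:sig} in $B_{13}^+$. Then
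\[
\|w\|_{L^2(B_2)}\leq e^{2\tau}\|w\|_{L^2(B_1)}+e^{-\tau/4}\|w\|_{L^2(B_{12})}.
\]
\end{cor}

\begin{proof}
Let $\chi$ be a radial cut-off function, supported in $A_{3/4,10}$ and equal to one on $A_{1,8}$. Then $\chi w$ is admissible in \eqref{eq:carl}, and
\[
\cL_*(\chi w)=\chi(\cL_*-\cL)w+2a_*\nabla\chi\cdot\nabla w+w\cL_*\chi .
\]
Let $B$ be a ball of radius $1/\tau$. H\"older's inequality gives $\|\nabla(a-a_*)\|_{L^2(B)}\leq C\tau^{-\frac32+\frac3p}$. Together with \eqref{eq:local} and \eqref{eq:moll} this yields
\[
\|\cL_*(\chi w)\|_{L^2(B)}\leq C\big(\ell_*^{1-\frac3p}\tau^2+\tau^{1+\frac3p}\big)\|w\|_{L^2(2B)}\leq C\tau^{1.45}\|w\|_{L^2(2B)}.
\]
On $2B$ the weight $e^{\tau\phi}$ varies by a bounded factor. Summing over a covering, we obtain from \eqref{eq:carl}
\[
\|e^{\tau\phi}w\|_{L^2(A_{1,8})}\leq C\tau^{-0.05}\|e^{\tau\phi}w\|_{L^2(\cA)}.
\]
For large $\tau$ the left hand side is therefore at most $\|e^{\tau\phi}w\|_{L^2(\cA\setminus A_{1,8})}$. The claim follows, since $\phi\geq0.45$ on $A_{1,2}$, $\phi\leq2.05$ on $A_{1/2,1}$ and $\phi\leq0.175$ on $A_{8,12}$.
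\end{proof}

\subsection{Proof of Lemma \ref{lem:weight}}\label{sec:weight}
We begin with the convex function which was mentioned in the introduction.

\begin{lem}\label{lem:convex}
Let $x_1,\dots,x_M\in\R^3$ and $L>0$. Then there are a smooth convex function $g$ and unit vectors $\nu_1,\dots,\nu_M$ with
\[
|\nabla g|\leq LM^{\frac13},\qquad |D^2g|\leq C,\qquad|D^3g|\leq CL^{-1},
\]
and $D^2g\geq c\,\nu_i\otimes\nu_i$ on $B_{10L}(x_i)$ for each $i$.
\end{lem}

\begin{proof}
Let $B$ be the closed ball of volume $ML^3$ centered at the origin. Consider all measurable partitions of unity $\theta_1,\dots,\theta_M\geq0$ on $B$ with $\int\theta_i=L^3$, and their barycenters $y_i=L^{-3}\int y\,\theta_i(y)dy$. The attainable tuples $(y_1,\dots,y_M)$ form a compact convex set. Choose $\theta$ so as to minimize $\sum|x_i-y_i|^2$, and put $X_i=x_i-y_i$. Then $\theta$ maximizes the linear functional $\sum\int X_i\cdot y\,\theta_i(y)dy$. Hence there are Lagrange multipliers $c_i$ for the mass constraints such that $\theta_i$ vanishes almost everywhere outside the closed convex set
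\[
C_i=\{y\in B:\ X_i\cdot y-c_i=f(y)\},\qquad f(y):=\max_j\,(X_j\cdot y-c_j).
\]
Thus $y_i\in C_i$ and $|C_i|\geq L^3$. Consequently, there is $v_i$ with $|v_i|=L/2$ and $y_i+v_i\in C_i$.

Define
\[
g_0(x)=\max_{y\in B}\big(x\cdot y-f(y)-\tfrac12|y|^2\big).
\]
This is the Legendre transform of a $1$-strongly convex function on $B$. Therefore $0\leq D^2g_0\leq I$ and $\nabla g_0\in B$. If $x=X_i+y$ with $y\in C_i$, the maximum is attained at $y$, so that $\nabla g_0(x)=y$. It follows that $\nabla g_0(x_i+v_i)-\nabla g_0(x_i)=v_i$. As $\nabla g_0$ is $1$-Lipschitz,
\[
v_i\cdot\big(\nabla g_0(x+v_i)-\nabla g_0(x)\big)\geq\tfrac12|v_i|^2\qquad\text{for }|x-x_i|\leq L/8.
\]
Integrating in $x$, we find that the mean of $D^2g_0$ over $B_L(x_i)$ has an eigenvalue at least $c$. Let $\nu_i$ be a corresponding unit eigenvector and set $g=g_0*\eta_{24L}$. On $B_{10L}(x_i)$ the matrix $D^2g$ dominates a constant multiple of this mean.
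\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weight}]
\emph{Step 1: Decomposition of the metric.}
By \eqref{eq:trunc} we may write $a=a^0+b$ with $|\nabla a^0|\leq\epsilon_0$ and $\|\nabla b\|_{L^{60}}^{60}\leq CJ^{-181}$. Then
\[
a_*=a^0*\eta_{\ell_*}+b*\eta_1+\sum_{\ell}b_\ell,\qquad b_\ell=b*(\eta_\ell-\eta_{2\ell}),
\]
where $\ell$ runs through the $J$ scales $2^{-1},\dots,2^{-J}$. For each $\ell$ take a smooth partition of unity $\{\chi_q\}$, indexed by the dyadic cubes $q$ of side $\ell$, with $\chi_q$ supported in $2q$. Let $\lambda_q$ be the mean of $|\nabla b|$ over $10q$. Since $\eta_\ell-\eta_{2\ell}$ has integral zero, the inequalities of Poincar\'e and Jensen give
\begin{equation}\label{eq:pieces}
|D^i(\chi_qb_\ell)|\leq C\lambda_q\ell^{1-i}\ \ (0\leq i\leq3),\qquad \sum_q\lambda_q^{60}\ell^3\leq CJ^{-181}.
\end{equation}

Call $q$ \emph{bad} if $\lambda_q>J^{-2}$. The \emph{level} of a bad cube is the smallest power of two $\Theta$ with $\Theta\geq\max\{J,\lambda_q\}$. The bad cubes of level $\Theta$ and side $\ell$ form the \emph{class} $(\Theta,\ell)$. By \eqref{eq:pieces}, the cubes of one class have total volume at most $\Theta^{-60}$. Indeed, at the lowest level this volume is at most $CJ^{120-181}$, and at the other levels $\lambda_q>\Theta/2$. For a nonempty class we thus have
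\begin{equation}\label{eq:scales}
\ell_*\leq\ell\leq\Theta^{-20},\qquad L:=\Theta^3\ell\leq\Theta^{-17}.
\end{equation}
In particular, there are finitely many levels.

A dyadic cube $Q$ of side $L$ is \emph{active} for the class if it contains a cube of the class. The active cubes have total volume at most $\Theta^{-51}$. Let $x_Q$ be the center of $Q$, and let $b_Q$ be the sum of the $\chi_qb_\ell$ over the cubes $q\subset Q$ of the class. We arrive at
\begin{equation}\label{eq:decomp}
a_*=a^{g}+\sum_{(\Theta,\ell)}\sum_{Q\text{ active}}b_Q,\qquad|\nabla a^g|\leq\epsilon_0+CJ^{-1},\qquad |D^ib_Q|\leq C\Theta\ell^{1-i}.
\end{equation}

\emph{Step 2: Construction.}
For each class we apply Lemma \ref{lem:convex} to the centers of its active cubes. This gives a convex function $g_{\Theta,\ell}$ with $|\nabla g_{\Theta,\ell}|\leq\Theta^{-17}$, and unit vectors $\nu_Q$. The weight will be
\[
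\phi=\phi_0+\text{const}+\sum_{(\Theta,\ell)}\Big(\Theta^{10}g_{\Theta,\ell}+\sum_{Q\text{ active}}\psi_Q\Big).
\]
We define the correctors $\psi_Q$ in order of increasing level. Let $\phi^{<\Theta}$ be the sum of $\phi_0$ and of all terms of level less than $\Theta$.

Let $Q$ be active for $(\Theta,\ell)$. Put $\alpha=a_*(x_Q)$ and $\Pi=\{\xi:\nu_Q\cdot\alpha\xi=0\}$. Let $\zeta$ be the orthogonal projection of $\nabla\phi^{<\Theta}(x_Q)$ onto $\Pi$. Choose an $\alpha$-orthonormal basis $\bar\xi_1,\bar\xi_2$ of $\Pi$, and put $Y_k=\alpha\bar\xi_k$. Because $\alpha\zeta$ lies in the span of $Y_1$ and $Y_2$, we have
\[
F_Q:=\sum_{k=1}^2G_{\alpha,\zeta}[b_Q](\bar\xi_k)=\p_{Y_1}f_1+\p_{Y_2}f_2 .
\]
Here $f_1,f_2$ are linear combinations of the entries of $b_Q$ with bounded constant coefficients. (The bound $|\zeta|\leq C$ follows inductively from Step 3.)

Let $\mathcal G(s)=\frac1{2\pi}\chi(|s|/L)\log(|s|/L)$ for $s\in\R^2$, where $\chi$ is a cut-off function which equals one near $0$ and is supported in $[0,1)$. Then $\Delta\mathcal G=\delta_0+\mathcal S$ with a smooth function $\mathcal S$, and
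\[
\|\nabla\mathcal G\|_{L^1}\leq CL,\qquad\|\nabla\mathcal S\|_{L^1}\leq CL^{-1}.
\]
Define
\[
\psi_Q(x)=-\int_{\R^2}\mathcal G(s)\,F_Q(x-s_1Y_1-s_2Y_2)\,ds .
\]
Both $\psi_Q$ and $b_Q$ are supported in $B_{10L}(x_Q)$. We move the derivatives in $F_Q$ onto $\mathcal G$, respectively $\mathcal S$, and use \eqref{eq:decomp}. This gives
\begin{equation}\label{eq:psi}
|\nabla\psi_Q|\leq C\Theta L,\qquad|D^2\psi_Q|\leq C\Theta^4,\qquad|D^3\psi_Q|\leq C\Theta^4\ell^{-1},
\end{equation}
and
\begin{equation}\label{eq:cancel}
\Big|\sum_{k=1}^2\Big(D^2\psi_Q(\alpha\bar\xi_k,\alpha\bar\xi_k)+G_{\alpha,\zeta}[b_Q](\bar\xi_k)\Big)\Big|\leq C\frac{\Theta\ell}{L}=C\Theta^{-2}.
\end{equation}
The sum in \eqref{eq:cancel} is a trace, so it is the same for every $\alpha$-orthonormal basis of $\Pi$.

\emph{Step 3: Size of the weight.}
Within a class, the balls $B_{10L}(x_Q)$ have bounded overlap. By \eqref{eq:scales} and \eqref{eq:psi}, the first, second and third derivatives of the contribution of one class are therefore bounded by $C\Theta^{-7}$, $C\Theta^{10}$ and $C\Theta^7\ell_*^{-1}$. Each level contains at most $J\leq\Theta$ classes. Summing over the dyadic levels, we obtain
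\begin{equation}\label{eq:levels}
|\nabla(\phi-\phi^{<\Theta})|\leq C\Theta^{-6},\qquad|D^2\phi^{<\Theta}|\leq C\Theta^{11}.
\end{equation}
As $J\leq\Theta\leq\ell_*^{-1/20}$, the same summation proves (a) and (b). Moreover, for $x\in B_{10L}(x_Q)$, \eqref{eq:levels}, \eqref{eq:scales} and \eqref{eq:moll} yield
\begin{equation}\label{eq:freeze}
|\nabla\phi(x)-\nabla\phi^{<\Theta}(x_Q)|+|a_*(x)-a_*(x_Q)|\leq C\Theta^{-6}.
\end{equation}

\emph{Step 4: Pseudoconvexity.}
Fix $x,\xi_1,\xi_2$ as in (c). Once the values $a_*(x)$ and $\nabla\phi(x)$ are fixed, \eqref{eq:Q} is linear in $D^2\phi$ and $\nabla a_*$. We can thus split $\cQ(\xi_1)+\cQ(\xi_2)$ according to \eqref{eq:decomp} and the definition of $\phi$.

The Euclidean trace of $D^2\phi_0$ on a plane which contains the radial direction equals $|x|^{-3}\geq12^{-3}$. By (a), if $\epsilon_0$ is small and $J$ is large, then $\phi_0$ and $a^g$ together contribute at least $2c_0:=\frac12 12^{-3}$.

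Now fix a class, and an active cube $Q$ with $x\in B_{10L}(x_Q)$. Put
\[
\vartheta_Q=\max_{k}|\nu_Q\cdot a_*(x)\xi_k|.
\]
Here we use that the dimension is three, so that $\Pi$ is a two-plane. By \eqref{eq:freeze}, the pair $\xi_1,\xi_2$ lies within $C(\vartheta_Q+\Theta^{-6})$ of an $\alpha$-orthonormal basis of $\Pi$. Since $\nabla\phi(x)$ is parallel to $\xi_1$, it lies within such a distance of $\Pi$, and hence, by \eqref{eq:freeze}, of $\zeta$. We compare with \eqref{eq:cancel}, using $|D^2\psi_Q|+|\nabla b_Q|\leq C\Theta^4$. It follows that $\psi_Q$ and $b_Q$ together contribute at least
\[
-C\Theta^4(\vartheta_Q+\Theta^{-6})-C\Theta^{-2}.
\]
On the other hand, $\Theta^{10}g_{\Theta,\ell}$ contributes a nonnegative amount, which is at least $c\,\Theta^{10}\vartheta_Q^2$. Only boundedly many cubes $Q$ are involved, and
\[
c\,\Theta^{10}\vartheta^2-C\Theta^4\vartheta\geq-C\Theta^{-2}\qquad\text{for all }\vartheta .
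\]
Thus the whole class contributes at least $-C\Theta^{-2}$. The sum over all classes is at least $-CJ\sum_{\Theta\geq J}\Theta^{-2}\geq-CJ^{-1}$. This proves (c).

\emph{Step 5: Symmetry.}
Let $a$ be reflection symmetric. We average $a^0$ with its reflection and use symmetric partitions of unity. Then bad and active cubes come in mirror pairs. We apply Lemma \ref{lem:convex} to the active cubes in the upper half-space and replace $g$ by $g+g\circ R$. For the cubes in the lower half-space we use the mirror images of $\nu_Q$ and $\psi_Q$. By induction, each $\phi^{<\Theta}$ is even, so these choices agree with the definitions in Step 2. All estimates persist, and (d) follows.
\end{proof}

\section{Consequences: Doubling and the Order of Vanishing}\label{sec:freq}

Corollary \ref{cor:three} will show that the frequency grows at most polynomially in $1/r$. The differential inequality below then upgrades this to boundedness. It also yields Theorem \ref{thm:osgood}.

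\subsection{A frequency inequality}
Here the dimension is arbitrary. Let $a(0)=I$, and let $w$ solve \eqref{eq:int} or \eqref{eq:sig} in a neighborhood of $\overline{B_{r_0}}$, where $r_0\leq1$. Put $\mu=ax\cdot x/|x|^2$ and $\varphi=r^2-|x|^2$. For $r\leq r_0$ define
\[
H(r)=\int_{B_r}\mu w^2\varphi,\qquad D(r)=\int_{B_r}(a\nabla w\cdot\nabla w)\varphi^2,\qquad N(r)=\frac{D(r)}{H(r)}.
\]
For $\lambda\geq0$ let $\mathcal E(\lambda)$ be the $L^p$ norm of $\nabla a$ on the set $\{|\nabla a|>\lambda\}$.

\begin{lem}\label{lem:freq}
Let $p\geq n+3$ and $H(r)>0$. Then
\begin{equation}\label{eq:HN}
rH'/H\leq C(1+N),\qquad N\leq C(1+rH'/H).
\end{equation}
If $N(r)\geq1$, then for every $\lambda\geq0$
\begin{equation}\label{eq:ode}
-N'/N\leq C\lambda+C\mathcal E(\lambda)\,(N/r)^{\frac{n+2}p}.
\end{equation}
The constants depend on $n$, $p$, the ellipticity and $\|\nabla a\|_{L^p}$.
\end{lem}

\begin{proof}
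\emph{Step 1: Derivatives of $H$ and $D$.}
Let $Z=ax/\mu$ and $\delta=|\nabla a|+r^{-1}\sup_{B_r}|a-I|$. Then $Z\cdot\nabla\varphi=-2|x|^2$ and $|DZ-I|\leq Cr\delta$ in $B_r$. In the case of \eqref{eq:sig}, $Z$ is tangential on $B_1'$. Consider the probability densities
\[
f_H=\mu w^2\varphi/H,\qquad f_D=(a\nabla w\cdot\nabla w)\varphi^2/D
\]
on $B_r$ (the second one is only needed if $D>0$). Testing the equation with $w\varphi^2$ gives $D=4\int\mu w\,\p_Zw\,\varphi$. We have
\[
rH'=2H-\int\mu w^2\p_Z\varphi,\qquad rD'=4D-\int(a\nabla w\cdot\nabla w)\p_Z(\varphi^2).
\]
Integrating by parts in the first identity, and using \eqref{eq:rellich} with $X=\varphi_+^2Z$ in the second one, we find
\begin{align}
\frac{rH'}{H}&=n+3+\frac N2+O\Big(r\int\delta f_H\Big),\label{eq:H'}\\
\frac{rD'}{D}&=n+3+\frac8D\int\mu(\p_Zw)^2\varphi+O\Big(r\int\delta f_D\Big).\notag
\end{align}
By the Cauchy--Schwarz inequality, $\frac8D\int\mu(\p_Zw)^2\varphi\geq N/2$. Hence
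\begin{equation}\label{eq:N'}
-N'/N\leq C\int\delta\,(f_H+f_D).
\end{equation}

\emph{Step 2: Error terms.}
Let $\rho=r-|x|$. By \eqref{eq:local} on $B_{\rho/4}(x)$ we have $f_H\leq C\rho^{-n-2}$, and, if $N\geq1$, also $f_D\leq C\rho^{-n-2}$. Let $f$ be one of these densities. As $n+2\leq p-1$, Jensen's inequality gives
\[
\|f\|_{L^{p'}}\leq C\Big(\int f\rho^{-\frac{n+2}{p-1}}\Big)^{\frac{p-1}p}\leq C\Big(\int\frac f\rho\Big)^{\frac{n+2}p}.
\]
Splitting $\nabla a$ at height $\lambda$ in the potential estimate which underlies Morrey's inequality, we get $r^{-1}\sup_{B_r}|a-I|\leq C\lambda+C\mathcal E(\lambda)r^{-\frac{n+1}p}$. Since $\int f/\rho\geq1/r$, it follows that
\begin{equation}\label{eq:err}
\int\delta f\leq C\lambda+C\mathcal E(\lambda)\Big(\int\frac f\rho\Big)^{\frac{n+2}p}.
\end{equation}
Differentiating under the integral and using $\varphi\leq2r\rho$ shows that
\[
\int f_H/\rho\leq H'/H,\qquad\int f_D/\rho\leq D'/D.
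\]
Now \eqref{eq:HN} follows from \eqref{eq:H'}, \eqref{eq:err} with $\lambda=0$, and Young's inequality. The bound \eqref{eq:ode} is trivial if $N'\geq0$. Otherwise $D'/D\leq H'/H\leq CN/r$, and it follows from \eqref{eq:N'} and \eqref{eq:err}.
\end{proof}

\begin{rmk}\label{rmk:doubling}
Suppose that $H(r_1)>0$ and that $N$ is bounded on $\{r<r_1:H(r)>0\}$. By \eqref{eq:HN}, $H$ is then positive on $(0,r_1)$ and $H(2r)\leq CH(r)$ for small $r$. Thus $w$ is doubling at $0$.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:3d}}
We may assume $p=200$. We normalize the point under consideration to be the origin, with $a(0)=I$. Choose $r_0\leq1$ such that $|a-I|\leq\epsilon_0$ in $B_{r_0}$, and normalize $\|w\|_{L^2(B_{r_0})}\leq1$. We claim:
\begin{equation}\label{eq:claim}
\text{If }w(y)\neq0\text{ for some }y\in B_{r_0/2},\text{ then $w$ is doubling at }0.
\end{equation}
For \eqref{eq:sig} we require here that $y\in B_{r_0/2}'$. Such a point exists if $0\in\Gamma_w$, so the claim implies (ii). Since $r_0$ is locally uniform, the claim also shows that the interior of the zero set of a solution of \eqref{eq:int} is relatively closed. Thus (i) follows by connectedness.

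\emph{Step 1: One propagation step.}
Let $x$ lie on the segment from $y$ to $0$, and let $r$ be small. We rescale $B_{24r}(x)$ to $B_{24}$. Outside $B_{13}$ we join the rescaled metric to the constant $a(x)$ by a radial cut-off. By Morrey's inequality, the resulting metric $\tilde a$ satisfies $\|\nabla\tilde a\|_{L^p(\R^3)}^p\leq Cr^{197}$. Hence, for small $r$, \eqref{eq:small} holds for all $\tau\geq\tau_0$ with $\log\tau\leq5/r$. Corollary \ref{cor:three} with $\tau=8\sigma$ shows that, for $\tau_0\leq\sigma\leq e^{4/r}$,
\begin{equation}\label{eq:step}
\|w\|_{L^2(B_{2r}(x))}\geq e^{-\sigma}\quad\Longrightarrow\quad\|w\|_{L^2(B_r(x))}\geq e^{-18\sigma}.
\end{equation}

\emph{Step 2: A lower bound.}
Fix a small $r_1$ with $\|w\|_{L^2(B_{r_1}(y))}\geq e^{-1/r_1}$. We move the center from $y$ to $0$ in at most $1/r_1$ steps of length at most $r_1$, and apply \eqref{eq:step} in each of them. This gives $\|w\|_{L^2(B_{r_1})}\geq e^{-\sigma_1}$ with $\sigma_1=18^{1/r_1}/r_1$. All values of $\sigma$ which occur are at most $\sigma_1\leq e^{4/r_1}$, as required.

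Next we halve the radius repeatedly. As $18^j\sigma_1\leq\exp(4\cdot2^j/r_1)$, we may continue to use \eqref{eq:step}, and we obtain $\|w\|_{L^2(B_{2^{-j}r_1})}\geq\exp(-18^j\sigma_1)$. Since $18<2^5$, we infer
\[
\log H(r)\geq-Cr^{-5}\qquad\text{for all small }r,
\]
where $C$ now depends on $w$.

\emph{Step 3: Conclusion.}
We apply the mean value theorem to $\log H$ on dyadic intervals and use \eqref{eq:HN}. This gives arbitrarily small radii $r_2$ with $N(r_2)\leq Cr_2^{-5}$. By \eqref{eq:ode} with $\lambda=0$, we have $(N^{-1/50})'\leq Cr^{-1/50}$ wherever $N\geq1$. Therefore
\[
\max\{1,N(r)\}^{-1/50}\geq c\,r_2^{1/10}-Cr_2^{49/50}\qquad\text{for }r<r_2.
\]
If $r_2$ is small, the right hand side is positive. Thus $N$ is bounded, and Remark \ref{rmk:doubling} proves \eqref{eq:claim}. \qed

\subsection{Proof of Theorem \ref{thm:osgood}}
As before, it suffices to prove that $w$ is doubling at $0$ if $a(0)=I$ and $H(r_0)>0$. Take $p=n+3$. Because $P(s)\geq\sqrt s$, we have $s^p\leq Ce^{P(s)/2}$. Hence $\mathcal E(C_0\lambda)\leq Ce^{-P(\lambda)/2p}$, where $C_0$ accounts for the linear normalization. We use \eqref{eq:ode} at height $C_0\lambda$, with $P(\lambda)=2p\log(N/r)$. Since $P^{-1}(\sigma)\leq\sigma^2$, we obtain
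\[
-(\log N)'\leq CP^{-1}\big(2p\log(N/r)\big)\leq CP^{-1}(4p\log N)+C\log^2r
\]
wherever $N\geq e$. Let $\Omega(s)=\int_1^s d\sigma/P^{-1}(4p\sigma)$. Then
\[
-\frac d{dr}\,\Omega\big(\max\{1,\log N\}\big)\leq C(1+\log^2r),
\]
and the right hand side is integrable. Writing $1/P^{-1}(\sigma)=\int_{P^{-1}(\sigma)}^\infty s^{-2}ds$ and using Fubini's theorem, we see that the assumption on $P$ means $\Omega(\infty)=\infty$. Thus $N$ is bounded, and Remark \ref{rmk:doubling} applies. \qed

\section{Failure of Unique Continuation in Higher Dimensions}\label{sec:counter}

\subsection{Doubling the rate of decay}
We work in $\R^4$ with the coordinates $(t,y,x_2,x_3)$. Let $m(t,y)>0$ be a smooth function such that $m$, $1/m$ and all derivatives of $m$ are bounded, and put $a_m=\diag(1,1,m,m)$. The case $m=1$ is enough for a solution which vanishes on a half-space. The general case is needed for arbitrary sets $K$.

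Let $k$ be large, $1\leq M\leq k^{1/24}$ and $T=1/M$. Let $\Psi(t)$ be a smooth function whose derivative $\kappa=\Psi'$ takes values in $[k,2k]$ and satisfies
\[
\kappa=2k\ \text{ for }t\leq\tfrac T3,\qquad\kappa=k\ \text{ for }t\geq\tfrac{2T}3,\qquad|\kappa^{(i)}|\leq C_ikM^i.
\]
Set $\ell=k^{-1/4}$, and choose $h\in[k^{-1/6},2k^{-1/6}]$ with $kh\in\pi\Z$. The \emph{bands} are
\[
E=\{\dist(y,h+2h\Z)\leq\ell\}.
\]
They occupy a fraction $\ell/h\leq k^{-1/12}$ of space.

\begin{prop}[One building block]\label{prop:block}
If $k$ is large enough, there are a smooth function $U$ and a smooth symmetric tensor field $b$ on $\R^4$ with $\dv((a_m+b)\nabla U)=0$, such that:
\begin{itemize}
\item[(i)] For $t\notin[\frac T5,\frac{4T}5]$ we have $b=0$ and $U=e^{\Psi}\cos(\kappa y)$.
\item[(ii)] On $\{y=0\}$ we have $b=0$, $U=e^\Psi$ and $\p_yU=0$.
\item[(iii)] $|b|\leq Ck^{-1/6}$ and $|\nabla b|\leq Ck^{-1/12}+CM\,\mathbf 1_E$.
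\item[(iv)] $|D^iU|\leq C_ik^i\exp(\Psi+k^{3/4})$ for all $i\geq0$.
\end{itemize}
The constants and the lower bound for $k$ depend only on the bounds for $m$.
\end{prop}

We postpone the proof to Section \ref{sec:block}.

\subsection{Proof of Theorem \ref{thm:counter}}
\emph{Step 1: A solution supported in a half-space.}
Let $s_j=P^{-1}(j/100)$. Then $s_j\to\infty$, $s_j\leq j^2$, and
\[
\sum_{j\geq1}\frac1{s_j}=\int_{s_1}^\infty\#\{j:s_j\leq s\}\,\frac{ds}{s^2}\leq100\int_{s_1}^\infty\frac{P(s)}{s^2}\,ds<\infty.
\]
Let $m$ and a constant $C_*\geq1$ be given. Put
\[
k_j=2^j,\qquad M_j=s_j/C_*,\qquad t_j=\sum_{i\geq j}1/M_i.
\]
Let $j_0$ be so large that $t_{j_0}<\frac12$ and that Proposition \ref{prop:block} applies to $(k_j,M_j)$ for all $j\geq j_0$. On $\{t_{j+1}\leq t\leq t_j\}$ we use the block with these parameters, translated in $t$. We multiply the blocks by positive constants so that the functions $\Psi$ match. By (i), the blocks then fit together smoothly. For $t\geq t_{j_0}$ we continue with the harmonic function in (i) and with $b=0$. For $t\leq0$ we put $U=0$ and $b=0$.

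On the $j$-th block, $j>j_0$, we have
\[
\Psi\leq\Psi(t_{j_0})-k_{j-1}/M_{j-1}\leq\Psi(t_{j_0})-c\,k_j^{23/24}.
\]
By (iv), $U$ is therefore smooth across $\{t=0\}$, and by (iii), $b$ is continuous there. Consequently, $\dv((a_m+b)\nabla U)=0$ in $\R^4$.

\emph{Step 2: A solution supported in a slab.}
Let $\mathcal I=(x^*-\frac\lambda2,x^*+\frac\lambda2)$ be a component of $(-2,2)\setminus K$. Put $z=x_1+ix_{n+1}$ and
\[
f(z)=\cos\big(\pi(z-x^*)/\lambda\big)\qquad\text{on the rectangle }\ \overline{\mathcal I}\times[-1,1].
\]
There $f$ is at most two-to-one, and $\Ree f\geq0$ with equality exactly on the vertical sides. On $\mathcal I$ the function $f$ is real and positive. Moreover, $|f'|^2=(\pi/\lambda)^2|1-f^2|$. Hence $|f'|$ is bounded from below on $\{\Ree f\leq\frac12\}$, and we can choose $m$ such that $m\circ f=|f'|^{-2}$ on this set.

Let $\Phi(x_1,x_{n+1},x_2,x_3)=(f(z),x_2,x_3)$, where $\mathbb C$ is identified with the $(t,y)$-plane. With $U$ and $b$ from Step 1, define
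\[
w_{\mathcal I}=U\circ\Phi,\qquad b_{\mathcal I}=|f'|^2\,(D\Phi)^{-1}(b\circ\Phi)(D\Phi)^{-T},
\]
where $b_{\mathcal I}=0$ on $\{\Ree f>t_{j_0}\}$. We extend both by zero to $x_1\notin\mathcal I$. They are independent of the remaining variables, and the remaining entries of $b_{\mathcal I}$ are zero.

On $\{\Ree f\leq\frac12\}$, the tensor $I+b_{\mathcal I}$ is the pull-back of $a_m+b$, by the choice of $m$. On $\{\Ree f>t_{j_0}\}$, the function $w_{\mathcal I}$ is harmonic. Thus $w_{\mathcal I}$ is smooth and solves \eqref{eq:int} with the metric $I+b_{\mathcal I}$. By (ii), on $B_1'\cap\{x_1\in\mathcal I\}$ we have $b_{\mathcal I}=0$, $w_{\mathcal I}>0$ and $\p_{n+1}w_{\mathcal I}=0$.

By (iii) there is a constant $C_{\mathcal I}\geq1$, independent of $C_*$ and $j_0$, with the following properties. On the preimage of the $j$-th block,
\[
|b_{\mathcal I}|\leq C_{\mathcal I}2^{-j/6},\qquad
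|\nabla b_{\mathcal I}|\leq\begin{cases}C_{\mathcal I}M_j&\text{on the preimage of the bands},\\ C_{\mathcal I}2^{-j/12}&\text{elsewhere},\end{cases}
\]
and the preimage of these bands in $B_1$ has measure at most $C_{\mathcal I}2^{-j/12}$. We choose $C_*=C_{\mathcal I}$. If $j_0$ is large, then $|b_{\mathcal I}|\leq\epsilon$ and
\begin{equation}\label{eq:orlicz}
\int_{B_1\cap\{|\nabla b_{\mathcal I}|>1\}}e^{P(|\nabla b_{\mathcal I}|)}\leq C_{\mathcal I}\sum_{j\geq j_0}e^{j/100}\,2^{-j/12}\leq\lambda .
\end{equation}
As $b_{\mathcal I}$ is continuous, and smooth away from two hyperplanes, it belongs to $W^{1,1}(B_1)$.

\emph{Step 3: Conclusion.}
Set
\[
a=I+\sum_{\mathcal I}b_{\mathcal I},\qquad w=\sum_{\mathcal I}\epsilon_{\mathcal I}w_{\mathcal I},
\]
where the $\epsilon_{\mathcal I}>0$ are so small that the second series converges in $C^\infty(\overline{B_1})$. The slabs are disjoint, and their widths add up to at most $4$. By \eqref{eq:orlicz}, the first series converges in $W^{1,1}$ and $a\in\mathcal W_P$. The field $a\nabla w=\sum\epsilon_{\mathcal I}(I+b_{\mathcal I})\nabla w_{\mathcal I}$ is a uniformly convergent sum of divergence free fields, so $w$ solves \eqref{eq:int}. The remaining properties follow from Step 2. \qed

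\subsection{Proof of Proposition \ref{prop:block}}\label{sec:block}
We first construct an approximate solution with exponentially small errors. These are then absorbed into the metric by the following formulae.

\begin{lem}\label{lem:absorb}
Let $U$ be a smooth function and $X$ a smooth vector field. In each of the following cases, the symmetric tensor field $B$ satisfies $\dv(B\nabla U)=\dv X$.
\begin{itemize}
\item[(a)] Suppose that $\nabla U\neq0$ on the support of $X$. Let
\[
B=|\nabla U|^{-2}\big(X\otimes\nabla U+\nabla U\otimes X-(X\cdot\nabla U)I\big).
\]
\item[(b)] Suppose that $X$ is independent of $x_i$ and that $X\cdot e_i=0$. Suppose further that $\p_iU=-\omega v\sin(\omega x_i)$ on the support of $X$, with a constant $\omega>0$ and a smooth function $v>0$. Let
\[
B=-\frac{2\sin(\omega x_i)}{\omega v}\,(X\otimes e_i+e_i\otimes X)-\Big(\frac{2X\cdot\nabla U}{\omega^2v^2}+\frac{\cos(\omega x_i)\dv X}{\omega^2v}\Big)e_i\otimes e_i .
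\]
\end{itemize}
\end{lem}

\begin{proof}
In (a) we have $B\nabla U=X$. In (b),
\[
B\nabla U=2\sin^2(\omega x_i)X+\frac{\sin(2\omega x_i)}{2\omega}(\dv X)e_i,
\]
and the divergence of this field is $(2\sin^2(\omega x_i)+\cos(2\omega x_i))\dv X=\dv X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
We write $f=O_\ell(\delta)$ if $|D^if|\leq C_i\delta\ell^{-i}$ for all $i\geq0$. The parameters satisfy
\begin{equation}\label{eq:param}
Mh^2\leq\ell,\qquad M^2h\leq2k^{-1/12},\qquad M\ell\leq k^{-1/6},\qquad \sqrt k=k\ell^2 .
\end{equation}

\emph{Step 1: The solution between the bands.}
For $|y|\leq h$ consider the map
\[
S=(S_1,S_2)=\big(\Psi-\tfrac12\kappa'y^2,\ \kappa y\big),\qquad
DS=\begin{pmatrix}\kappa-\frac12\kappa''y^2&-\kappa'y\\ \kappa'y&\kappa\end{pmatrix}.
\]
Put $\alpha_0=\det(DS)\,(DS^TDS)^{-1}$ and $\nabla^\perp=(\p_y,-\p_t)$. By Cramer's rule, $\alpha_0\nabla S_1=\nabla^\perp S_2$ and $\alpha_0\nabla S_2=-\nabla^\perp S_1$. Hence
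\begin{equation}\label{eq:CR}
\alpha_0\nabla(e^{S_1}\cos S_2)=\nabla^\perp(e^{S_1}\sin S_2).
\end{equation}
The matrix $\alpha_0$ is a smooth function of the small quantities $\kappa'y/\kappa$ and $\kappa''y^2/\kappa$. It equals $I$ if the second one vanishes, as $DS$ is then conformal. Thus $|D^i(\alpha_0-I)|\leq C_iM^2h^{2-i}$.

We extend these objects $2h$-periodically in $y$. They are then singular on the lines $y\in h+2h\Z$, and we modify them in the \emph{core} $E_0=\{\dist(y,h+2h\Z)\leq\ell/10\}$. Near $y=h$ we use a partition of unity in $y$, on the scale $\ell$, to interpolate
\begin{itemize}
\item between $\frac12y^2$ and $\frac12(y-2h)^2$, which gives a function $q$,
\item between $e^{i\kappa y}$ and $e^{i\kappa(y-2h)}$, which gives a function $W$.
\end{itemize}
The two parabolas differ by $2h(y-h)$, so that $q'=O_\ell(h)$. We also cut off $\alpha_0-I$ inside the core, which gives a smooth matrix $\alpha=I+O_\ell(M^2h^2)$. Define
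\[
\psi=\Psi-\kappa'q,\qquad V+iV^*=e^\psi W,\qquad X_0=\alpha\nabla V-\nabla^\perp V^*.
\]
Then $\dv(\alpha\nabla V)=\dv X_0$. For $t\notin[\frac T3,\frac{2T}3]$ we have $\alpha=I$ and $V+iV^*=e^{\Psi+i\kappa y}$, because $kh\in\pi\Z$. Together with \eqref{eq:CR}, this shows that $X_0$ is supported in
\[
E_1=E_0\cap\{\tfrac T3\leq t\leq\tfrac{2T}3\}.
\]
Since $DS=\kappa(I+O(Mh))$, we also have
\begin{equation}\label{eq:gradV}
|\nabla V|\geq\tfrac k2e^\psi\qquad\text{outside }E_1.
\end{equation}

\emph{Step 2: The solution inside the bands.}
All bands are treated alike, so we fix the one around $y=h$. For the integers $j$ with $\frac T4\leq j\ell\leq\frac{3T}4$ put
\[
z_j=(j\ell,h),\qquad\rho_j=\frac{|(t,y)-z_j|}{\ell},\qquad\beta_j=1-2\rho_j^2,\qquad v_j=e^{\psi+\sqrt k\beta_j}.
\]
Let $\kappa_j=\kappa(j\ell)$ and $\omega_j=\kappa_j/\sqrt{m(z_j)}$. Let $i(j)=2$ for even $j$ and $i(j)=3$ for odd $j$. The discs $\{\rho_j<1\}$ with the same value of $i(j)$ are disjoint. On the $j$-th disc, \eqref{eq:param} gives
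\begin{align*}
\p_t\log v_j&=\kappa-\kappa''q+\sqrt k\,\p_t\beta_j=\kappa_j+O_\ell(kM\ell),\\
\p_y\log v_j&=-\kappa'q'+\sqrt k\,\p_y\beta_j=O_\ell(kMh).
\end{align*}
The larger of these two errors, the second one, enters $|\nabla\log v_j|^2$ only through its square, and $M^2h^2\leq M\ell$. This is what allows the bands to be thin. We obtain
\[
\alpha\nabla\log v_j\cdot\nabla\log v_j=\kappa_j^2+O_\ell(k^2M\ell),\qquad \dv(\alpha\nabla\log v_j)=O_\ell(kMh/\ell).
\]
As $kMh/\ell\leq k^2M\ell$, it follows that
\begin{equation}\label{eq:gamma}
\gamma_j:=\frac{\dv(\alpha\nabla v_j)}{\omega_j^2v_j}=m+O_\ell(M\ell).
\end{equation}

Let $\chi_j$ and $\tilde\chi_j$ be fixed smooth functions of $\rho_j$, with values in $[0,1]$, such that
\begin{itemize}
\item $\chi_j=1$ for $\rho_j\leq0.8$ and $\chi_j=0$ for $\rho_j\geq0.9$,
\item $\tilde\chi_j=1$ for $\rho_j\leq0.9$ and $\tilde\chi_j=0$ for $\rho_j\geq1$.
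\end{itemize}
Summing over all discs in all bands, we define
\begin{gather*}
U=V+\sum_j\chi_jv_j\cos(\omega_jx_{i(j)}),\\
a_0=\diag(\alpha,m_2,m_3),\qquad m_i=m+\sum_{i(j)=i}\tilde\chi_j(\gamma_j-m).
\end{gather*}
The function $U$ satisfies (i) and (ii). It satisfies (iv) because $\psi+\sqrt k\leq\Psi+CkMh^2+\sqrt k\leq\Psi+k^{3/4}$. By Step 1, \eqref{eq:gamma} and \eqref{eq:param}, the tensor $a_0-a_m$ has all the properties which are required of $b$ in (i)--(iii).

By the definition of $\gamma_j$, the $j$-th summand of $U$ is an exact solution for $a_0$ wherever $\chi_j=1$. Therefore
\[
\dv(a_0\nabla U)=\dv X_0+\sum_j\dv X_j,
\]
where
\[
X_j=\frac{\sin(\omega_jx_{i(j)})}{\omega_j}\Big(\dv\big(\alpha\nabla(\chi_jv_j)\big)-\chi_j\dv(\alpha\nabla v_j)\Big)e_{i(j)}.
\]
The field $X_j$ is supported in $\{0.8\leq\rho_j\leq0.9\}$, where $\beta_j\leq-0.28$. Let $\beta^*=\max\{0,\max_j\beta_j\}$. Together with their derivatives up to order two,
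\[
X_0,\ X_j\text{ and }U\text{ are bounded by }\quad k^Ce^{\psi},\quad k^Ce^{\psi-0.28\sqrt k}\quad\text{and}\quad k^Ce^{\psi+\sqrt k\beta^*},
\]
respectively.

\emph{Step 3: Absorbing the errors.}
We split the fields $X_0$ and $X_j$ by partitions of unity in $(t,y)$ and apply Lemma \ref{lem:absorb} to each piece. Note that on $\{\rho_j\leq0.8\}$ we have
\[
\p_{i(j)}U=-\omega_jv_j\sin(\omega_jx_{i(j)}).
\]
If we apply part (b) with $v=v_j$ to a piece $X$ of size $k^Ce^{\psi+\sqrt k\beta}$, then the resulting tensor satisfies
\begin{equation}\label{eq:Bsize}
|B|+|\nabla B|\leq k^C\exp\big(\sqrt k\,(\beta+\beta^*-2\beta_j)\big).
\end{equation}
There are three types of pieces.

\emph{The core.} Write $X_0$ as a sum of pieces supported in $E_1\cap\{|t-j\ell|\leq0.55\ell\}$. On the $j$-th of these sets, $\rho_j\leq0.8$, $\beta_j\geq0.375$ and $\beta^*\leq\beta_j+0.2$. The piece is independent of $x_2$ and $x_3$ and has no components in these directions. Hence part (b) applies with $v_j$. The exponent in \eqref{eq:Bsize} is at most $-0.175\sqrt k$.

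\emph{Overlaps of neighboring discs.} Let $\theta$ be a smooth function with $\theta(s)=0$ for $s\leq-0.1$ and $\theta(s)=1$ for $s\geq-0.05$. Consider the pieces $\theta(\beta_{j\pm1})X_j$, which we omit if the disc with index $j\pm1$ does not exist. On the support of such a piece, $\rho_{j\pm1}<0.8$ and $\beta^*=\max\{0,\beta_{j\pm1}\}$. The piece is independent of $x_{i(j\pm1)}$ and has no component in this direction, because $i(j\pm1)\neq i(j)$. This is where we need four dimensions. Hence part (b) applies with $v_{j\pm1}$. The exponent in \eqref{eq:Bsize} is at most $(-0.28+0.2)\sqrt k$.

\emph{The rest of $X_j$.} On the support of $\big(1-\theta(\beta_{j+1})-\theta(\beta_{j-1})\big)X_j$, all the functions $\beta_{j'}$ are at most $-0.05$. This set is disjoint from $E_1$, since $\beta^*\geq0.48$ on $E_1$. By \eqref{eq:gradV} we thus have $|\nabla U|\geq\frac k4e^\psi$ on it. Hence part (a) applies and gives $|B|+|\nabla B|\leq k^Ce^{-0.28\sqrt k}$.

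All these tensors $B$ are supported in $E\cap\{\frac T5\leq t\leq\frac{4T}5\}$, and their supports have bounded overlap. Thus
\[
b=a_0-a_m-\sum B
\]
satisfies (i)--(iii) for large $k$, and $\dv((a_m+b)\nabla U)=0$.
\end{proof}

\end{document}
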